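\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathsf M}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\by}{\mathbf y}
\newcommand{\init}{\operatorname{in}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum Q systems with matter: From rigidity to S-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

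\begin{abstract}
The quantum Q-system and its $t$-deformation belong to a family of algebras of difference operators, the quantized K-theoretic Coulomb branches, indexed by a simple group $G$ and a representation $N$. We show that when the beta function of $(G,N)$ is not zero, every automorphism preserves the conserved quantities, and the time evolution has finite index in the automorphism group. When the beta function vanishes, we construct a second time evolution, whose conserved quantities are 't Hooft operators, for all but finitely many pairs $(G,N)$. In particular, if $G$ is exceptional or has rank at least $8$, the algebra has an S-duality if and only if the gauge theory is conformal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quantum $Q$-system of type $A_r$ comes with a distinguished automorphism, its discrete time evolution, and with a distinguished commutative subalgebra, generated by the conserved quantities. Di Francesco and Kedem \cite{DFK17} asked what this algebra is and what place the conserved quantities occupy in it, and presented it as a quotient of a quantum current algebra. Their $t$-deformation \cite{DFK19} leads to the spherical double affine Hecke algebra (DAHA). There the modular group acts, the time evolution is one among infinitely many, and the conserved quantities can be traded for the Macdonald operators.

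Both algebras are now understood as members of one family. To a simple group $G$ and a representation $N$, Braverman, Finkelberg and Nakajima \cite{BFN} attach a quantized K-theoretic Coulomb branch $\A(G,N)$. It models the algebra of line operators of a four-dimensional $\mathcal N=2$ gauge theory \cite{Kap,CW23,Ga26}. The $Q$-system is the case $N=0$ \cite{CW19}, and the DAHA is the case $N=\mathfrak g$. Every member has a time evolution, whose conserved quantities are the characters of $G$, or Wilson lines. The one-loop beta function is the invariant form
\begin{equation}\label{beta}
\beta(\la,\mu)=\operatorname{tr}_N(\la\mu)-\operatorname{tr}_{\mathfrak g}(\la\mu),
\end{equation}
and the theory is called conformal when $\beta=0$. Conformal theories are expected to have S-dualities, that is, further weakly coupled descriptions whose Wilson lines are magnetic operators of the original one. Argyres and Seiberg \cite{AS} discovered that the dual gauge group can be as small as $SU(2)$; see also \cite{AW,Ga12}. The time evolution of a dual description should be an automorphism of $\A(G,N)$ which moves the Wilson lines.

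For $N=\mathfrak g$ such automorphisms are due to Cherednik \cite{Ch}. They also exist for the DAHA of type $C^\vee C_n$ \cite{St}, whose relation to a symplectic gauge theory is studied in \cite{Yo}. For $SL_2$ they were related to skein algebras by Allegretti and Shan \cite{AlS1,AlS2}. These constructions rely on a Hecke algebra or on a surface, and neither is available for a general pair $(G,N)$.

The main result of this paper is that the beta function decides the matter. If $\beta\ne0$, the conserved quantities are determined by the abstract algebra, and the time evolution generates the automorphism group up to finite index. This holds for all $G$ and $N$. If $\beta=0$, we construct a dual time evolution. The construction covers every conformal theory with an exceptional gauge group, and every infinite family of conformal theories with a classical gauge group. It leaves open a finite number of conformal theories with classical gauge group of rank at most $7$.

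The plan is the following. Section 2 defines the algebras and states the results. Section 3 collects the properties of conserved quantities which survive an arbitrary isomorphism. Section 4 proves the rigidity theorem, and reduces the duality theorem to the existence of difference operators with prescribed behavior at infinity. These operators are constructed in Section 5. Section 6 discusses the remaining cases.

\section{A quantum Q system with matter}

\subsection{The algebra $\A(G,N)$}

Let $\kk$ be an algebraically closed field of characteristic zero. Let $q\in\kk^*$ be not a root of unity, and fix compatible powers $q^s$, $s\in\Q$. Let $G$ be simple and simply connected, of rank $r$, with Weyl group $W$, weight lattice $P$, coroot lattice $Q^\vee$ and highest root $\theta$. We write $\kk[P]$ for the span of the monomials $x^\nu$, $\nu\in P$, and set
$$T=\operatorname{Spec}\kk[P],\qquad Z=\kk[P]^W .$$
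Let $N$ be a finite-dimensional representation of $G$. Each irreducible summand carries a mass $m\in\kk^*$, and we assume that no nonzero power of a mass is a power of $q$. Throughout, $\al$ runs over the roots and $\chi$ over the nonzero weights of $N$, with multiplicity, and $m_\chi$ is the mass attached to $\chi$.

Let $\Lambda\supset Q^\vee$ be a lattice of coweights on which the weights of $N$ are integral. Let $\D$ be the algebra of difference operators
$$D=\sum_{\la\in\Lambda}f_\la T_\la,\qquad f_\la\in\kk(P),\qquad T_\la x^\nu=q^{\nu(\la)}x^\nu T_\la ,$$
with finite support $\supp D=\{\la: f_\la\neq0\}$. Let $\cO$ be $\kk[P]$ with all the $1-q^jx^\al$, $j\in\Z$, inverted. With the usual $q$-Pochhammer symbol, set
\begin{equation}\label{ula}
p_\la=\prod_{\chi(\la)>0}(m_\chi x^\chi;q)_{\chi(\la)},\qquad
u_\la=\frac{p_\la}{\prod_{\al(\la)>0}(x^\al;q)_{\al(\la)}} .
\end{equation}

\begin{defn}\label{defA}
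The algebra $\A=\A(G,N)$ is spanned by the $W$-invariant operators $D=\sum f_\la T_\la$, supported in one coset of $Q^\vee$, such that $DZ\subset Z$ and $f_\la\in p_\la\cO$ for all $\la$.
\end{defn}

This is an algebra because $p_{\la+\mu}$ divides $p_\la(x)p_\mu(q^\la x)$. It contains $Z$ as a maximal commutative subalgebra.

\subsection{Residues and leading terms}

The next lemma is the multiplicative form of a result of Klyuev \cite{Kl}, modeled on \cite{GKV}.

\begin{lemma}\label{residue}
Let $D=\sum f_\la T_\la$ be $W$-invariant and supported in one coset of $Q^\vee$, with $f_\la\in\cO$. Then $DZ\subset Z$ if and only if, along each divisor $q^jx^\al=1$, the $f_\la$ have at most simple poles and
$$f_\la+f_{\la'}\ \text{ is regular, where }\ \la'=s_\al\la+j\al^\vee .$$
\end{lemma}
\begin{proof}
At a generic point $x$ of a component of the divisor, the stabilizer in $Q^\vee\rtimes W$ is generated by the reflection $s:x\mapsto q^{-j\al^\vee}s_\al x$. Hence the points $q^\la x$ have distinct images in $T/W$, except that $\la$ and $\la'$ give the same image. By the Chinese remainder theorem, the contributions of the classes $\{\la,\la'\}$ to $Dz$ may be examined separately. If $\la=\la'$, the condition is that $f_\la$ be regular. If $\la\ne\la'$, then $T\to T/W$ is \'etale at $q^\la x$, so $h=T_\la z$ has an arbitrary jet at $x$. The contribution is $f_\la h+f_{\la'}(h\circ s)$. It is regular for all $h$ exactly under the stated conditions.
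\end{proof}

\begin{lemma}\label{leading}
Let $W_\la$ be the stabilizer of $\la$.

\noindent (i) If $D\in\A$ and $\la$ is a vertex of the convex hull of $\supp D$, then $f_\la\in u_\la\kk[P]^{W_\la}$.

\noindent (ii) For $g\in\kk[P]^{W_\la}$, there is an element of $\A$ supported in the convex hull of $W\la$ with $f_\la=gu_\la$.
\end{lemma}
\begin{proof}
(i) Suppose that $f_\la$ has a pole along $q^jx^\al=1$, where we may assume $\al(\la)\ge0$. Then $\la'\ne\la$ belongs to the support. The line $\la+\R\al^\vee$ meets the convex hull in the segment $[s_\al\la,\la]$, so $0\le j<\al(\la)$. These are the poles of $u_\la$.

(ii) Assume $\la\ne0$, and let $T_\mu w$ act on $\Lambda_\R$ by $y\mapsto \mu+wy$. For $y,y'\in\Lambda_\R$ set
$$p(y,y')=\prod_\chi\ \prod_{\chi(y)\le j<\chi(y')}(1-m_\chi q^jx^\chi).$$
This is equivariant, $p(0,\mu)=p_\mu$, and $p(y,y'')$ divides $p(y,y')p(y',y'')$. Let $y_0=0,y_1,\dots,y_l=\la$ be the successive points of $[0,\la]$ at which some root with $\al(\la)>0$ is integral. Let $W_i\supset W_\la$ be the finite group generated by the affine reflections fixing $y_i$. Define
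$$\pi_i(f)=\sum_{w\in W_i/W_\la}w\left(\frac{f\;p(y_i,y_{i+1})}{\prod_{\al(\la)>0,\ \al(y_i)\in\Z}(1-q^{\al(y_i)}x^\al)}\right).$$
An invariant function cannot have a simple pole on a mirror, so $\pi_i$ maps $\kk[P]^{W_\la}$ to $\kk[P]^{W_i}$. Hence $\pi_0\,g\,\pi_1\cdots\pi_{l-1}T_\la$ maps $Z$ to $Z$. Its term indexed by $(w_0,\dots,w_{l-1})$ is a multiple of $T_\mu$, where $\mu$ is the endpoint of the broken line with vertices $w_0\cdots w_{i-1}y_i$, and the coefficient lies in $p(0,\mu)\cO$. The velocities of this line lie in $W\la$. So $\mu$ is in the convex hull of $W\la$, and $\mu=\la$ only for the straight line, which contributes $gu_\la$.
\end{proof}

Let $(\ ,\ )$ be the invariant form with $(\theta^\vee,\theta^\vee)=2$, and let $\la^\flat\in P$ be the weight $(\la,\cdot)$.

\begin{lemma}\label{moves}
(i) The formulas $\gamma(x^\nu)=x^\nu$, $\gamma(T_\la)=q^{(\la,\la)/2}x^{\la^\flat}T_\la$ define an automorphism of $\A$.

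\noindent (ii) Replacing a summand of $N$ of mass $m$ by its dual, of mass $q/m$, changes $\A$ by an isomorphism which fixes $Z$ and preserves supports.

\noindent (iii) For $G=SL(V)$ and $\Lambda=Q^\vee$, the algebra is unchanged if a summand $S^2V$ of mass $m$ is replaced by $\wedge^2V$ of mass $m$ and four copies of $V$ of masses $\pm\sqrt m,\pm\sqrt{qm}$.
\end{lemma}
\begin{proof}
For (ii), multiply $T_\la$ by $\prod(mx^\chi;q)_{\chi(\la)}^{-1}$, the product being over all weights of the summand. This is an automorphism of $\D$, and it exchanges the two divisibility conditions. In both (i) and (ii), the multipliers of $T_\la$ and $T_{\la'}$ agree on $q^jx^\al=1$. In (i) this is a direct substitution. In (ii), group $\chi$ with $s_\al\chi$ and use $(a;q)_{k+l}=(a;q)_k(aq^k;q)_l$. Lemma \ref{residue} therefore applies. In (iii), the $p_\la$ do not change.
\end{proof}

\subsection{Relation to the quantum $Q$-system}

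Take $G=SL_{r+1}$, $N=0$, and let $\Lambda$ be the full coweight lattice. Up to normalization, the difference operators which represent the quantum $Q$-system in \cite[Section 6]{DFK17} are the $\gamma$-translates of $\sum_{\la\in W\omega}u_\la T_\la$, with $\omega$ a fundamental coweight. The conserved quantities are the fundamental characters. For this reason we call $\gamma$ the \emph{time evolution} and $Z$ the algebra of \emph{conserved quantities}, for any $G$ and $N$.

For $\Lambda=Q^\vee$, Definition \ref{defA} is the residue description of the quantized K-theoretic Coulomb branch of \cite{BFN}. Indeed, the abelianization of the latter acts on $Z$, satisfies the divisibility condition, and has the leading terms of Lemma \ref{leading}. This argument is written out in homology in \cite{Kl}, where the K-theoretic version is also noted; compare \cite{SS,Te}. Our proofs use only Definition \ref{defA}.

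\subsection{Rigidity and duality}

\begin{thm}\label{rigid}
Suppose that $\beta\ne0$ for $(G,N)$. Then every isomorphism of $\kk$-algebras $\A(G',N')\to\A(G,N)$, for any lattices and masses, maps the conserved quantities onto the conserved quantities. The group generated by $\gamma$ has finite index in $\operatorname{Aut}\A(G,N)$.
\end{thm}

In the following list $V$ is the defining representation, the representations of exceptional groups are named by their dimension, and exponents are multiplicities.
\begin{equation}\label{list}
\begin{array}{ll}
\text{(I)}& SL_n:\ (V\oplus V^*)^n\ \text{ or }\ \wedge^2V\oplus V^3\oplus (V^*)^{n-1}\ (n\ge4);\quad Sp_{2n}:\ V^{2n+2};\\
& G_2:\ \mathbf 7^4;\quad F_4:\ \mathbf{26}^3;\quad E_6:\ (\mathbf{27}\oplus\mathbf{27}^*)^2;\quad E_7:\ \mathbf{56}^3;\\[2pt]
\text{(II)}& Spin_n:\ V^{n-2}\ (n\ge5);\\[2pt]
\text{(III)}& SL_n:\ \wedge^2V\oplus\wedge^2V^*\oplus(V\oplus V^*)^2\ (n\ge4);\quad Sp_{2n}:\ \wedge^2V\oplus V^4;\\[2pt]
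\text{(IV)}& \text{any } G:\ \mathfrak g.
\end{array}
\end{equation}

\begin{thm}\label{dual}
Let $\Lambda=Q^\vee$, and suppose that $(G,N)$ is in the list \eqref{list}, up to trivial summands and the moves of Lemma \ref{moves} (ii), (iii). Then $\A$ has a commutative subalgebra $Z^\vee\not\subset Z$ and an automorphism $\sigma$ fixing $Z^\vee$ pointwise, such that:

\noindent (i) the subalgebras $\sigma^n(Z)$, $n\in\Z$, are pairwise distinct;

\noindent (ii) for each $y\in\A$, the sequence $\sigma^n(y)$ satisfies a linear recursion relation with coefficients in $Z^\vee$.
\end{thm}

Case (IV) is Cherednik's, and is included because the same proof applies. In cases (I) and (II), $Z^\vee$ is the character ring of $SU(2)$, which is the kind of duality found by Argyres and Seiberg.

\begin{cor}\label{iff}
Suppose that $G$ is not one of $SL_n$ $(4\le n\le 8)$, $Sp_4$, $Sp_6$, $Spin_n$ $(7\le n\le14)$. Let $N$ be arbitrary and $\Lambda=Q^\vee$. The following are equivalent:

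\noindent (a) $\beta=0$;

\noindent (b) some automorphism of $\A$ does not preserve $Z$;

\noindent (c) $\operatorname{Aut}\A$ is not virtually cyclic.
\end{cor}
\begin{proof}
By the two theorems, it suffices to check that $\beta=0$ forces $(G,N)$ into the list. Let $\ell(N)=\frac12\sum\chi(\theta^\vee)^2$, so that $\beta=0$ means $\ell(N)=\ell(\mathfrak g)$. The irreducible representations with $\ell\le\ell(\mathfrak g)$ are tabulated in \cite{AVE}. For our groups they are $\mathfrak g$ and, up to duality, the following.
$$\begin{array}{l|l|l|l}
G&\text{representations}&\ell&\ell(\mathfrak g)\\ \hline
SL_n&V,\ \wedge^2V,\ S^2V&1,\ n-2,\ n+2&2n\\
Sp_{2n}&V,\ \wedge^2_0V&1,\ 2n-2&2n+2\\
Spin_n&V&2&2n-4\\
G_2,F_4,E_6,E_7&\mathbf 7,\ \mathbf{26},\ \mathbf{27},\ \mathbf{56}&2,\ 6,\ 6,\ 12&8,\ 18,\ 24,\ 36
\end{array}$$
After removing $S^2V$ by Lemma \ref{moves}, and identifying $\wedge^2V$ with $V^*$ for $SL_3$, the solutions of $\ell(N)=\ell(\mathfrak g)$ are those of \eqref{list}.
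\end{proof}

\section{Conserved quantities}

In this section $\beta$ is arbitrary.

\subsection{A linear recursion relation}

\begin{lemma}\label{recursion}
For $y\in\A$ and $z\in Z$ there is a relation $\sum_{i=0}^d z^i\,y\,c_i=0$ with $c_i\in Z$ and $c_d=1$.
\end{lemma}
\begin{proof}
We have $zf_\la T_\la=f_\la T_\la\, z(q^{-\la}x)$. Take $\sum c_is^i=\prod_{\la\in\supp y}(s-z(q^{-\la}x))$, which is $W$-invariant.
\end{proof}

\subsection{Degrees of conserved quantities}

A \emph{degree function} on $\A$ is a map $v$ from $\A\setminus0$ to a totally ordered $\Q$-vector space such that $v(\kk^*)=0$, $v(fg)=v(f)+v(g)$ and $v(f+g)\le\max(v(f),v(g))$. We call it \emph{fine} if $v(f)=v(g)$ implies that, for some $c\in\kk$, $f-cg$ is zero or has smaller degree.

\begin{lemma}\label{monomial}
Let $v$ be a degree function on $\A$. There is an additive map $l$ on $P$ such that $v(z)$ is the maximum of $l(\nu)$ over the monomials $x^\nu$ of $z$, for all $z\in Z$. Moreover:

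\noindent (i) if $v(z)\le0$ for one nonconstant $z\in Z$, then $v=0$ on $Z\setminus0$;

\noindent (ii) if $v$ is fine, then $v(Z\setminus 0)$ spans a space of dimension $r$.
\end{lemma}
\begin{proof}
Extend $v$ from $K=\operatorname{Frac}Z$ to a degree function $\tilde v$ on $\kk(P)$, with valuation ring $V_0$. Let $\la\in Q^\vee$ be regular, let $\tau$ be the shift $x\mapsto q^\la x$, and let $f=\sum_wp_{w\la}T_{w\la}\in\A$. The map $\sum z_ifz_i'\mapsto\sum z_i\,\tau(z_i')$ identifies $ZfZ$ with the ring $Z\cdot\tau Z$. Transporting $v$ and inverting $Z\setminus0$, we obtain an ultrametric function $\|\cdot\|$ on the field $F=K\cdot\tau K$ with
$$\|zh\|=v(z)+\|h\|=\|\tau(z)h\|\qquad(z\in K,\ h\in F).$$
The elements of $F$ which, as multipliers, do not increase $\|\cdot\|$ form a ring. Those which strictly decrease it form a proper ideal. Choose a valuation ring $V$ of $\kk(P)$ containing this ring, with maximal ideal containing this ideal. Then $V$ and $\tau^{-1}V$ both extend $v|_K$, so both are $W$-conjugate to $V_0$.

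The stabilizer of $V_0$ in $Q^\vee\rtimes W$ thus meets $W\tau W$ for every regular $\la$. Counting lattice points in large balls shows that it contains a subgroup of finite index of $Q^\vee$. A shift $\tau$ in this subgroup acts on the value group preserving the order. For a Laurent polynomial $h$, the sequence $\tilde v(\tau^nh)$ is then either constant or strictly monotone. It is constant, because the $\tau^nh$ span a finite-dimensional space. Each monomial of $h$ is a linear combination of such shifts of $h$, and so has degree at most $\tilde v(h)$. This proves the formula, with $l(\nu)=\tilde v(x^\nu)$.

A nonzero $W$-orbit in $P$ spans $P_\Q$ and has sum zero, which gives (i). If $v$ is fine, the residue field of $\tilde v$ is algebraic over $\kk$, hence equal to $\kk$. If $l(\nu)=0$ with $\nu\ne0$, then $\tilde v(x^\nu-c)=0$ for all $c\in\kk$, which is impossible. So $l$ is injective, which gives (ii).
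\end{proof}

\subsection{Automorphisms preserving the conserved quantities}

\begin{lemma}\label{stabilizer}
The group generated by $\gamma$ has finite index in the group of automorphisms $\phi$ of $\A$ with $\phi(Z)=Z$.
\end{lemma}
\begin{proof}
Let $I_\la$ be the kernel of the map $Z\otimes Z\to\kk[P]$, $z\otimes z'\mapsto z(x)z'(q^\la x)$. The fraction field of the image is $\kk(P)^{W_\la}$. The $I_\la$ are the prime annihilators of elements of the bimodule $\A$, so $\phi$ permutes them, preserving the degree $|W/W_\la|$ of that field over $K$. Taking $\la$ regular, we see that $\phi|_Z$ extends to an automorphism of $\kk[P]$ normalizing $W$. There are finitely many such automorphisms, since those which centralize $W$ have the form $x\mapsto cx^{\pm1}$ with $c\in T^W$. So we may assume that $\phi$ fixes $Z$ pointwise.

Then $\phi$ extends to $K\otimes_Z\A=\D^W$, which is the direct sum of the pairwise non-isomorphic simple bimodules $\kk(P)^{W_\la}$, $\la$ dominant. Hence $\phi(\sum f_\la T_\la)=\sum c_\la f_\la T_\la$ for a $W$-equivariant family $c_\la\in\kk(P)$. Since $\D=\kk(P)\D^W=\D^W\kk(P)$, this formula is multiplicative on all of $\D$, so $c_{\la+\mu}=c_\la(x)c_\mu(q^\la x)$. By Lemma \ref{leading}, $c_\la$ is a unit of $\kk[P]$, say $c_\la=\kappa_\la x^{B\la}$. The map $\phi\mapsto B$ is a homomorphism to the cyclic group $\operatorname{Hom}_W(\Lambda,P)$, and it is nonzero on $\gamma$. Its kernel consists of $W$-invariant characters $\kappa$ of $\Lambda$, so it is finite.
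\end{proof}

\section{Proofs}

Let $\M=P\oplus\Lambda$ and $X^{(\nu,\la)}=x^\nu T_\la$. Then $X^\ba X^\bb=q^{\omega(\ba,\bb)}X^\bb X^\ba$, where
$$\omega\big((\nu,\la),(\nu',\la')\big)=\nu'(\la)-\nu(\la').$$
A pair $\eta=(\xi,\mu)\in\Lambda_\R\oplus P_\R$ defines the linear form $\eta(\nu,\la)=\nu(\xi)+\mu(\la)$. Giving $X^\ba$ the degree $\eta(\ba)$ defines a degree function $\deg_\eta$ on $\D$, and we write $\init_\eta$ for the part of top degree. For $\mu=0$ we write $\deg_\xi$ and $\init_\xi$. Likewise, a total order on the group $\M$ defines a fine degree function, the leading exponent.

An element of $\A$ becomes a finite sum of monomials after multiplication by some factors $1-q^jx^\al$. The degrees of these factors are linear on each Weyl chamber. Hence $\deg_\eta y$, for $y\in\A$, is a $W$-invariant function of $\eta$, and it is convex and piecewise linear as long as $\xi$ stays in a closed Weyl chamber.

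\subsection{Rigidity: proof of Theorem \ref{rigid}}

Let $Z'\subset\A$ be the image of the conserved quantities of $\A(G',N')$. Lemmas \ref{recursion} and \ref{monomial} apply to $Z'$. For any total order on $\M$, the leading exponents of elements of $Z'$ span an $\omega$-isotropic subspace, of dimension the rank of $G'$. So this rank is at most $r$, and by symmetry it equals $r$. The subspace is therefore Lagrangian.

We first restrict the edges of Newton polytopes of elements of $Z'$.

\begin{lemma}\label{edge}
Let $z\in Z'$ and $y\in\A$ be nonzero. Suppose that the kernel of $\eta$ in $\M$ is $\Z\by$, and put $Y=X^\by$. Write
$$\init_\eta z=X^\ba F_1(Y),\qquad \init_\eta y=X^\bb F_2(Y),$$
with rational functions $F_1,F_2$ which are finite and nonzero at $0$. Let $a=\omega(\ba,\by)$ and $b=\omega(\bb,\by)$. If $a\ne0$, then $\deg F_2\ge\frac ba\deg F_1$.
\end{lemma}
\begin{proof}
Normalize $F_1(0)=1$, and solve $\Psi(q^{-a}Y)=F_1(Y)\Psi(Y)$ in $1+Y\kk[[Y]]$. Then
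$$\Psi^{-1}(\init_\eta z)\Psi=X^\ba,\qquad \Psi^{-1}(\init_\eta y)\Psi=X^\bb R(Y),\qquad R=F_2\,\frac{\Psi(Y)}{\Psi(q^{-b}Y)}.$$
Take the part of top degree in the relation $\sum z^iyc_i=0$ of Lemma \ref{recursion}, and conjugate it by $\Psi$. Each $\init_\eta c_i$ becomes a homogeneous series commuting with $X^\ba$. Since $a\ne0$, this is a multiple of a single monomial $X^{\bc_i}$ with $\omega(\ba,\bc_i)=0$. The exponents $i\ba+\bc_i$ which occur are congruent modulo $\by$ and orthogonal to $\ba$, so they are equal. We obtain a nontrivial relation $\sum\kappa_iR(q^{ia}Y)=0$ with $\kappa_i\in\kk$. As $q$ is not a root of unity, $R$ is a polynomial.

The rational function $S=R/F_2$ satisfies $S(q^{-a}Y)/S(Y)=F_1(Y)/F_1(q^{-b}Y)$. Evaluating at $Y=\infty$ gives $-a\deg S=b\deg F_1$. Therefore $0\le\deg R=\deg F_2-\frac ba\deg F_1$.
\end{proof}

Suppose now that some $z\in Z'$ is not in $Z$. Let $\la\ne0$ be a dominant vertex of the convex hull of $\supp z$. There is a regular dominant $\mu\in P$ whose maximum on $\supp z$ is attained only at $\la$. By Lemma \ref{leading}, the coefficient of $T_\la$ in $z$ is $gu_\la$ with $g\in\kk[P]$.

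\begin{lemma}\label{homog}
The number $\nu(\la)$ is the same for all monomials $x^\nu$ of $g$.
\end{lemma}
\begin{proof}
Otherwise the Newton polytope of $g$ has an edge with primitive direction $\nu$ and $\nu(\la)\ne0$. Let $y$ be the element of Lemma \ref{leading} (ii) with coefficient $u_\la$. Choose $\xi$ generic among the forms exposing this edge, and $\eta=(\xi,\mu')$ with $\mu'$ generic and close to a large multiple of $\mu$. Then $\by=(\nu,0)$ and $\init_\eta z=\init_\xi(g)\init_\eta y$. In Lemma \ref{edge} we have $a=b=\nu(\la)$ and $\deg F_1>\deg F_2$, a contradiction.
\end{proof}

Fix a small generic $\delta\in\Lambda_\R$, and let $x^{e_\pm}$ be the leading monomial of $gu_\la$ in the direction $\pm\la+\delta$. By Lemma \ref{homog}, $g$ makes the same contribution to both, so \eqref{ula} gives
\begin{equation}\label{diff}
e_+-e_-=\sum_{\chi(\la)>0}\chi(\la)\chi-\sum_{\al(\la)>0}\al(\la)\al .
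\end{equation}
Put $\ba_\pm=(e_\pm,\la)$ and $\eta_\pm=\pm\omega(\ba_\pm,\cdot)=\pm(\la,-e_\pm)$.

\begin{lemma}\label{bounded}
We have $\deg_{\eta_\pm}z\le0$.
\end{lemma}
\begin{proof}
Choose $\eta_0=(\pm\la+\delta,\mu')$, injective on $\M$, for which the leading exponent of $z$ is $\ba_\pm$. Consider $\eta_s=\eta_0+s\eta_\pm$ for $s\ge0$. Along this ray, $\eta_s(\ba_\pm)$ is constant and $gu_\la$ keeps the single leading monomial $x^{e_\pm}$. The first component of $\eta_s$ stays in one open Weyl chamber, which is $\pm w$ times the dominant chamber for some $w\in W_\la$. Since $\eta_\pm$ is rational and $\eta_0$ is injective, the kernel of $\eta_s$ in $\M$ has rank at most one.

If $\deg_{\eta_\pm}z>0$, there is a first $s$ at which other monomials of $z$ reach the degree of $X^{\ba_\pm}$. At this value, $\init_{\eta_s}z=X^{\ba_\pm}F_1(Y)$ with $F_1$ a nonconstant polynomial and $\eta_\pm(\by)>0$. Thus $\pm a>0$. The $\Lambda$-component of $\by$ is a positive multiple of $\la_1-\la$, for some $\la_1\ne\la$ in $\supp z$.

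Let $y\in Z$ be the orbit sum of $x^{\pm w\mu}$. Then $\init_{\eta_s}y=x^{\pm w\mu}$, so $F_2=1$. Moreover $\pm b$ is a positive multiple of $(w\mu)(\la-\la_1)$, which is positive. So $b/a>0$, contradicting Lemma \ref{edge}.
\end{proof}

Let $w_0$ be the longest element of $W$, and $\la^*=-w_0\la$. The points $\eta_+$ and $w_0\eta_-$ have dominant first components $\la$ and $\la^*$. By Lemma \ref{bounded} and convexity, $\deg_\eta z\le0$ on the segment between them. By Lemma \ref{monomial} (i), $\deg_\eta$ vanishes on $Z'\setminus0$ along the whole segment.

Order $\M$ first by the midpoint of the segment, then by its direction, and then arbitrarily. The leading exponents of $Z'$ are killed by both $\eta_+$ and $w_0\eta_-$. In other words, the Lagrangian subspace which they span is orthogonal to $\ba_+$ and $w_0\ba_-$. It therefore contains both vectors, and
$$0=\omega(\ba_+,w_0\ba_-)=(e_+-e_-)(\la^*).$$
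By \eqref{diff}, this reads
\begin{equation}\label{half}
\sum_{\chi(\la)>0}\chi(\la)\chi(\la^*)=\frac12\sum_\al\al(\la)\al(\la^*).
\end{equation}
Now transport $Z'$ to $\A(G,N^*)$ by Lemma \ref{moves} (ii), which preserves supports. The same argument gives \eqref{half} with the sum taken over $\chi(\la)<0$. Adding the two identities yields $\beta(\la,\la^*)=0$.

But $\beta$ is a nonzero multiple of $(\ ,\ )$, and two nonzero dominant coweights of a simple group have positive scalar product. This contradiction shows that $Z'\subset Z$. Equality holds because $Z'$ is maximal commutative. The last assertion of Theorem \ref{rigid} follows from Lemma \ref{stabilizer}. \qed

\subsection{A second time evolution: reduction of Theorem \ref{dual}}

From now on $\Lambda=Q^\vee$. The vanishing of $\beta$ enters through a lower bound on degrees.

\begin{lemma}\label{positive}
Suppose that $\beta=0$. Let $\xi$ be a dominant coweight with $-\xi\in W\xi$ and
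\begin{equation}\label{balanced}
\sum_\chi|\chi(\xi)|\,\chi=0 .
\end{equation}
Then $\deg_\xi D\ge0$ for all nonzero $D\in\A$.
\end{lemma}
Condition \eqref{balanced} is automatic when $N\simeq N^*$.
\begin{proof}
Let $\la$ be a dominant vertex of the convex hull of $\supp D$, and write $f_\la=gu_\la$. We have $\deg_\xi D=\deg_{-\xi}D$ and $\deg_\xi g+\deg_{-\xi}g\ge0$. Hence
\begin{align*}
2\deg_\xi D&\ge\deg_\xi u_\la+\deg_{-\xi}u_\la=\sum_{\chi(\la)>0}\chi(\la)|\chi(\xi)|-\sum_{\al(\la)>0}\al(\la)|\al(\xi)|\\
&=\frac12\sum_\chi|\chi(\la)\chi(\xi)|-\frac12\sum_\al\al(\la)\al(\xi)\ \ge\ \frac12\beta(\la,\xi)=0 .
\end{align*}
The second line uses \eqref{balanced} and the dominance of $\la$ and $\xi$.
\end{proof}

\begin{thm}\label{criterion}
Let $L\subset Q^\vee$ be a sublattice, $W'\subset GL(L)$ a finite group, and $\rho:L\to\kk^*$ a character. Put $t^\la=\rho(\la)T_\la$ for $\la\in L$, and let $\kk[L]$ be the span of the $t^\la$. Let $0\ne\xi\in L$, and assume that:

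\noindent (a) every root which vanishes on $\xi$ vanishes on $L$;

\noindent (b) $\deg_\xi\ge0$ on $\A\setminus0$;

\noindent (c) every nonzero $p\in\kk[L]^{W'}$ equals $\init_\xi H_p$ for some $H_p\in\A$.

\noindent Then the conclusions of Theorem \ref{dual} hold, with $Z^\vee=\{H_p\}\simeq\kk[L]^{W'}$.
\end{thm}

The automorphism $\sigma$ is conjugation by a Gaussian in the spectral variables of $Z^\vee$. This idea is Cherednik's \cite{Ch}. In one variable it also underlies the Lusztig automorphism of the $q$-Onsager algebra \cite{BK,Ter}. The point here is that (b) supplies all the relations needed for the conjugation to preserve $\A$.

\begin{proof}
By (b), $H_p$ is unique and $p\mapsto H_p$ is an algebra homomorphism.

\emph{Step 1: diagonalization.} Let $\cG\subset\D$ be generated by the monomials and by the $(1-q^jx^\al)^{-1}$ with $\al(\xi)=0$. By (a), it is graded by $L^*=\operatorname{Hom}(L,\Z)$, and $p(t)u=u\,p(q^\nu t)$ for $u\in\cG_\nu$. Let $\cG'=\bigoplus_\nu\cG_\nu\otimes_{\kk[L]}\kk(L)$, and complete it in the direction of decreasing $\deg_\xi$. Expanding the remaining denominators embeds $\A$ in the completion.

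Suppose that $H_p=p+\partial(p)+\cdots$, where $\partial(p)$ is homogeneous of a fixed negative degree and the dots are lower terms. Then $\partial$ is a derivation, and its components $\partial_\nu$ have $\nu\ne0$. Writing $p^\nu=p(q^\nu t)$, the identity $\partial(pp')=\partial(p'p)$ gives
$$\partial_\nu(p)\,(p'^{\,\nu}-p')=\partial_\nu(p')\,(p^\nu-p).$$
Since $p^\nu\ne p$ for some $p$, we get $\partial(p)=[p,u]$ for some $u\in\cG'$, and conjugation by $1+u$ removes $\partial$. Iterating, we may change the embedding so that $H_p=p$ for all $p$. Each $y\in\A$ is then a series $\sum_\nu y_\nu$ with $y_\nu\in\cG'_\nu$.

\emph{Step 2: the series are finite.} The ring $B=Z^\vee\otimes Z^\vee$ acts by left and right multiplication. On $\cG'_\nu$ it acts through the map $p\otimes p'\mapsto p^\nu p'\in\kk(L)$. The kernels $J_\nu$ of these maps are prime ideals of the same dimension, and $J_\nu=J_{\nu'}$ only if $\nu'\in W'\nu$.

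We use induction on $\deg_\xi y$, which is possible by (b). Let $J$ be the product of the $J_\nu$ over the finitely many weights $\nu$ of $\init_\xi y$. A finite set of generators of $J$ sends $y$ to elements of $\A$ of lower degree, and these have finitely many components. So $Jy_\nu=0$ for almost all $\nu$. For such $\nu$, either $y_\nu=0$ or $J\subset J_\nu$, and the latter holds for finitely many $\nu$. Thus $\A\subset\cG'$.

\emph{Step 3: the Gaussian.} Choose an even, positive definite, $W'$-invariant form on $L^*$, with associated map $\nu\mapsto\nu^\sharp\in L$. Put $g_\nu(t)=q^{\nu(\nu^\sharp)/2}\,t^{\nu^\sharp}$ and $d=|W'|$. Since $g_{\nu+\nu'}(t)=g_\nu(q^{\nu'}t)g_{\nu'}(t)$, the formula
$$\sigma\Big(\sum y_\nu\Big)=\sum y_\nu\, g_\nu^{\,d}$$
defines an automorphism of $\cG'$, which fixes $Z^\vee$. We claim that for each finite $S\subset L^*$, the families $(g_\nu^{\pm d})_{\nu\in S}$ lie in the image of $B\to\bigoplus_{\nu\in S}\kk[L]$. By Step 2, this gives $\sigma^{\pm1}(y)\in By\subset\A$.

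The target is a finite $B$-module, so the claim can be checked after completion at each closed point $(b_1,b_2)$ of $T'/W'\times T'/W'$, where $T'=\operatorname{Spec}\kk[L]$. There is nothing to prove unless $b_1$ and $b_2$ come from the same orbit of $L^*\rtimes W'$ on $T'$. For the element $w:t\mapsto q^\nu w't$ of this group put $g_w(t)=g_\nu(w't)$, so that $g_{w_1w_2}(t)=g_{w_1}(w_2t)g_{w_2}(t)$. The stabilizer $\Sigma$ of a point $t_0$ of the orbit embeds in $W'$. The function
$$\Gamma_0=\prod_{w\in\Sigma}g_w^{-d/|\Sigma|}$$
satisfies $\Gamma_0(wt)=g_w(t)^d\,\Gamma_0(t)$ for $w\in\Sigma$. Hence the rule $\Gamma(wt)=g_w(t)^d\,\Gamma_0(t)$, for $t$ near $t_0$, defines an invertible formal germ $\Gamma$ at each point of the orbit. These germs are $W'$-invariant, so they descend to formal germs at $b_1$ and $b_2$. The element $\Gamma\otimes\Gamma^{-1}$ of the completion of $B$ maps to $\Gamma(q^\nu t)/\Gamma(t)=g_\nu^d$, and its inverse maps to $g_\nu^{-d}$. This proves the claim.

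\emph{Step 4: properties of $\sigma$.} Let $S$ be a finite $W'$-stable set containing the weights of $y$, and write $\prod_{\nu\in S}(s-g_\nu^d)=\sum_jC_js^j$. Then $C_j\in Z^\vee$ and $\sum_j\sigma^{n+j}(y)C_j=0$ for all $n$. This is (ii).

The automorphism $\sigma$ has infinite order, because nonconstant elements of $Z$ have positive degree. If $\sigma^n(Z)=Z$ for some $n\ne0$, Lemma \ref{stabilizer} gives $\sigma^{n'}=\gamma^k$ with $n'\ne0$, and hence $k\ne0$. But $\gamma^k$ fixes only $Z$, while $\sigma$ fixes $Z^\vee\not\subset Z$. This proves (i).
\end{proof}

\section{The dual conserved quantities}

We now complete the proof of Theorem \ref{dual}, by checking the hypotheses of Theorem \ref{criterion} for each entry of \eqref{list}. In every case $L=\Z\xi$ or $\xi$ is regular, which gives (a), and (b) follows from Lemma \ref{positive}. It remains to establish (c).

\subsection{Case (I): the minimal 't Hooft operator}

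Let $\xi=\theta^\vee$, $L=\Z\xi$ and $W'=\{\pm1\}$. All weights of $N$ satisfy $|\chi(\xi)|\le1$. Only one entry is not self-dual. For it, the sums \eqref{balanced} for $\wedge^2V$, $V$ and $V^*$ are $n-4$, $1$ and $-1$ times $\epsilon_1+\epsilon_n$, so \eqref{balanced} holds. Following the form of Macdonald's quasi-minuscule operator \cite{Mac00}, define
\begin{equation}\label{H}
H=\sum_{\la\in W\xi}u_\la\,(T_\la-1).
\end{equation}
For $\la=\al^\vee$ and $z\in Z$, the function $(T_\la-1)z$ is divisible by $1-qx^\al$. The remaining poles of $Hz$ are simple and lie on mirrors of $W$, so they cancel. Thus $H\in\A$.

\begin{lemma}
We have $\init_\xi H=c\,(T_\xi-1)+(T_{-\xi}-1)$ for some $c\in\kk^*$.
\end{lemma}
\begin{proof}
Clearly $\init_\xi u_{-\xi}=1$. The initial form of $u_\xi$ is a monomial with exponent
$$\sum_{\chi(\xi)>0}\chi(\xi)\chi-\sum_{\al(\xi)>0}\al(\xi)\al=\frac12\beta(\xi,\cdot)+\frac12\sum_\chi|\chi(\xi)|\chi=0 .$$
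For $\la\in W\xi$, the conditions $\beta=0$ and \eqref{balanced} give
\begin{equation}\label{Bdef}
4\deg_\xi u_\la=\sum_\chi|\chi(\la)\chi(\xi)|-\sum_\al|\al(\la)\al(\xi)| .
\end{equation}
We show that this is negative for $\la\ne\pm\xi$.

If $\la$ and $\xi$ are not orthogonal, they are coroots of a long-root subgroup $SL_3$. The nontrivial summands of $N$ and of $\mathfrak g/\mathfrak{sl}_3$ under this subgroup all have dimension $3$. As $\beta=0$, the first has six more such summands than the second. Each contributes $1$ to \eqref{Bdef}, and the roots of $\mathfrak{sl}_3$ contribute $10$. So \eqref{Bdef} equals $-4$.

Suppose that $\la$ and $\xi$ are orthogonal. For $SL_n$, the contributions of $V$, $\wedge^2V$ and $\mathfrak g$ are $0$, $4$ and $8$. For $Sp_{2n}$, those of $V$ and $\mathfrak g$ are $0$ and $4$. The case does not occur for $G_2$. For $F_4$, $E_6$ and $E_7$, all invariant quartic forms are proportional, so $\sum\chi^4-\sum\al^4$ is a multiple of the square of the quadratic form. Its value at $\xi$ is $-24$, because $\beta=0$ and only the roots $\pm\theta$ take values outside $\{0,\pm1\}$. Its value at $s\la+s'\xi$ is therefore $-24(s^2+s'^2)^2$. Every nonzero term of \eqref{Bdef} equals $1$, so \eqref{Bdef} is one sixth of the coefficient of $s^2s'^2$, namely $-8$.
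\end{proof}

With $t=\sqrt c\,T_\xi$, the initial form of $(H+c+1)/\sqrt c$ is $t+t^{-1}$. This gives (c).

\begin{example}
For $SL_2$ with $N=V^4$, \eqref{H} is the Askey--Wilson operator. For $G_2$ with $N=\mathbf 7^4$, use variables with $x_1x_2x_3=1$, and let $T_{ij}$ multiply $x_i$ by $q$ and $x_j$ by $q^{-1}$. Summing over the permutations $(i,j,k)$ of $(1,2,3)$, we have
$$H=\sum\frac{\prod_{s=1}^4(1-m_sx_i)(1-m_s/x_j)}{(1-x_i)(1-\frac1{x_j})(1-\frac{x_i}{x_k})(1-\frac{x_k}{x_j})(1-\frac{x_i}{x_j})(1-q\frac{x_i}{x_j})}\,(T_{ij}-1),$$
and $c=(m_1m_2m_3m_4)^2/q$.
\end{example}

\subsection{Case (II): orthogonal groups}

Let $\xi=2\epsilon_1$, $L=\Z\xi$ and $W'=\{\pm1\}$. The operator $E=\sum_{\la=\pm\epsilon_i}u_\la T_\la$ has only simple poles, on mirrors of $W$. It belongs to the algebra defined by the cocharacter lattice of $SO_n$, so $E^2\in\A$. For $i\ne1$, $u_{\pm\epsilon_i}$ has negative degree, because of the factor $1-x_1x_i^{\pm1}$ in its denominator. We have $\init_\xi u_{-\epsilon_1}=1$. The roots with $\al(\epsilon_1)=1$ add up to $(n-2)\epsilon_1$, so $\init_\xi u_{\epsilon_1}$ is a constant $c\ne0$. Hence $\init_\xi E^2=c^2T_\xi+2c+T_{-\xi}$, which gives (c).

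\subsection{Case (III): antisymmetric tensors}

For $Sp_{2n}$ the operators below are those of van Diejen \cite{vD}, and we adapt his construction to $SL_n$.

For $K\subset\{1,\dots,n\}$, consider the vectors $\la\in\{0,\pm1\}^K$, required to have sum zero in the case of $SL_n$. Let $|\la|$ be the number of nonzero entries for $Sp_{2n}$, and half this number for $SL_n$. Let $K_\la\subset K$ be the set of zero entries. Let $u^K_\la$ be the product \eqref{ula} restricted to the weights and roots involving only indices in $K$. Define
$$H_j^K=\sum_{|\la|\le j}u_\la^K\,U^{K_\la}_{j-|\la|}\,T_\la ,$$
where $U_0^K=1$ and the functions $U_j^K$, $j\geq1$, are determined recursively by $H_j^K\cdot1=0$. We omit $K$ when it is the full set.

\begin{lemma}
The operators $H_j$ belong to $\A$.
\end{lemma}
\begin{proof}
The divisibility condition is clear. We show by induction on $|K|$ that $H_j^K$ satisfies the conditions of Lemma \ref{residue}, and that $U_j^K$ has poles only on divisors $qx^\al=1$. For $\la\ne0$, the coefficient $f_\la$ has only simple poles. On $x^\al=1$ the residue condition follows from symmetry. On $qx^\al=1$ the singular coefficients come in pairs $\la$, $\la'=\la-\al^\vee$, where $\la'$ vanishes at the indices occurring in $\al$.

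Suppose that $\la'\ne0$. Then $f_\la$ and $f_{\la'}$ are the coefficients of $T_{\al^\vee}$ and $T_0$ in $H_{j-|\la'|}^{K_{\la'}}$, multiplied by those factors of $u_\la^K$ and $u_{\la'}^K$ which involve an index $l$ with $\la'_l\ne0$. These factors agree on the divisor. For $SL_n$, with $\al=\epsilon_a-\epsilon_b$ and $\la'_l=1$, the ones involving $a$ or $b$ are
$$\frac{(mx_lx_a;q)_2}{(x_l/x_b;q)_2}\qquad\text{and}\qquad\frac{(1-mx_lx_a)(1-mx_lx_b)}{(1-x_l/x_a)(1-x_l/x_b)},$$
which are equal for $x_b=qx_a$. The case $\la_l'=-1$ is symmetric. For $Sp_{2n}$, we may assume by symmetry that the entries of $\la$ are nonnegative. With $\varphi(y)=(1-my)/(1-y)$, the factors are $\prod_a\varphi(x_lx_a)\varphi(qx_lx_a)$ and $\prod_a\varphi(x_lx_a)\varphi(x_l/x_a)$, over the indices $a$ of $\al$. They are equal for $qx^\al=1$. So $f_\la+f_{\la'}$ is regular by induction.

Finally, $f_0=-\sum_{\la\ne0}f_\la$. This gives the condition for the pair $\al^\vee,0$ and the assertion about $U_j^K=f_0$.
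\end{proof}

For $Sp_{2n}$, let $k=n$, $L=Q^\vee=\Z^k$ and $\xi=(n,\dots,1)$. For $SL_n$, let $k=\lfloor n/2\rfloor$,
$$L=\{\la:\la_{n+1-i}=-\la_i\}\simeq\Z^k,\qquad \xi=(n-1,n-3,\dots,1-n).$$
In both cases let $W'$ be the group of signed permutations of $\Z^k$. By the recursion, the coefficient of $T_\la$ in $H_j$ is a signed sum of products
\begin{equation}\label{chain}
u=u^{K_1}_{\la^1}\cdots u^{K_p}_{\la^p},\qquad K_1=\{1,\dots,n\},\quad K_{a+1}=(K_a)_{\la^a},\quad\la^1=\la .
\end{equation}

\begin{lemma}\label{chainlemma}
For $SL_n$ we have $\deg_\xi u\le0$, with equality if and only if all $\la^a$ lie in $L$.
\end{lemma}
\begin{proof}
From \eqref{ula} and $\sum\la_i=0$ one finds
$$4\deg_\xi u^K_\la=\sum_{i,l\in K}\Big(|\la_i+\la_l|\,|\xi_i+\xi_l|-|\la_i-\la_l|\,|\xi_i-\xi_l|\Big),$$
where the diagonal terms come from $(V\oplus V^*)^2$. Let $S_a$ be the support of $\la^a$, let $S_0=K_{p+1}$, and put
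$$s_{il}=|\xi_i+\xi_l|-|\xi_i-\xi_l|=2\operatorname{sgn}(\xi_i\xi_l)\min(|\xi_i|,|\xi_l|).$$
A pair $(i,l)$ lying in two different blocks contributes $s_{il}$ to $4\deg_\xi u$. A pair inside $S_a$, $a\ge1$, contributes $s_{il}+2\la_i^a\la^a_l\max(|\xi_i|,|\xi_l|)$. A pair inside $S_0$ contributes nothing. The sum of all the $s_{il}$ is zero, by the symmetry of $\xi$. Since $\la^a$ has sum zero, we may replace $\max$ by $-\min$. Therefore
$$2\deg_\xi u=-\int_0^\infty\bigg[\sum_{a\ge1}\Big(\sum_{i\in S_a,\ |\xi_i|>y}\la_i^a\Big)^2+\Big(\sum_{i\in S_0,\ |\xi_i|>y}\operatorname{sgn}\xi_i\Big)^2\bigg]dy ,$$
and the lemma follows.
\end{proof}

When all $\la^a$ lie in $L$, each factor of \eqref{chain} has a constant initial form:
\begin{equation}\label{constant}
\init_\xi u^K_\la=\prod_{i}c^{\la_i+|\la_i|}\prod_{i<l}\tau^{\la_i+\max(|\la_i|,|\la_l|)},
\end{equation}
with $i,l$ running over $K\cap\{1,\dots,k\}$. For $Sp_{2n}$ this is immediate from \eqref{ula}. Here $\tau$ is the mass of $\wedge^2V$, and $qc^2$ is the product of the other four masses.

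For $SL_n$, the involution $\epsilon_i\mapsto-\epsilon_{n+1-i}$ fixes $L$ and permutes the weights and roots. So it fixes the exponent of the initial monomial, and this exponent may be computed by restriction to $L$. On $L$, the weights of $\wedge^2V\oplus\wedge^2V^*$ have the same nonzero restrictions as the roots other than $\pm(\epsilon_i-\epsilon_{n+1-i})$. Each such root restricts to $\pm2\epsilon_i$, and is balanced by four weights $\pm\epsilon_i$ of $(V\oplus V^*)^2$. This gives \eqref{constant}, where $\tau$ is the product of the masses of $\wedge^2V$ and $\wedge^2V^*$, and $qc^2$ is the product of the other four masses, multiplied by $\tau$ if $n$ is odd.

Put $t_i=c\,\tau^{k-i}T_i$, where $T_i$ is the shift by the $i$-th basis vector of $L$. If $\la\in\Z^k$ has $s$ nonzero entries, \eqref{constant} gives
$$\init_\xi(u_\la T_\la)=t^\la\prod_{i=1}^sc\,\tau^{k-i}.$$
By Lemma \ref{chainlemma} and \eqref{constant}, the part of degree zero of $U^{K_\la}_{j-s}$ is a constant depending only on $j$ and $s$. Hence, for $1\le j\le k$, $\init_\xi H_j$ is a linear combination of the elementary symmetric functions $e_s(t_1+t_1^{-1},\dots,t_k+t_k^{-1})$ with $s\le j$, in which $e_j$ has a nonzero coefficient. These combinations generate $\kk[L]^{W'}$, which gives (c).

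\subsection{Case (IV): Macdonald operators}

Take $L=Q^\vee$, $W'=W$, and let $\xi$ be the sum of the positive coroots. For $p\in\kk[L]^W$, let $H_p$ be the restriction to $Z$ of $p(Y)$, where the $Y^\la$ are Cherednik's operators with Hecke parameter equal to the mass $m$. It is a $W$-invariant difference operator preserving $Z$. Its coefficients lie in $\cO$ and are bounded at infinity. Its initial form is $p$, with the $T_\la$ rescaled by a fixed character \cite{Ch,Mac03}. In any product of Demazure--Lusztig operators, the coefficient of an element $w$ of the affine Weyl group is divisible by $1-mq^jx^\al$ for each positive affine root $\al+j$ made negative by $w^{-1}$ \cite{GKV}. For $\la$ dominant and $w\in T_\la W$, these include all the factors of $p_\la$. So $H_p\in\A$, which gives (c).

This completes the proof of Theorem \ref{dual}.

\section{Discussion/Conclusion}

The conserved quantities of the quantum $Q$-system were originally found from its dynamics. Theorem \ref{rigid} shows that they can be recovered from the algebra $\A(G,0)$ alone, and so can the dynamics, up to finite index. The same holds after adding any matter with $\beta\ne0$. The modular symmetry of the $t$-deformation is thus tied to the equality of the indices of $N$ and $\mathfrak g$, and Theorem \ref{dual} shows that this equality produces dualities well beyond the reach of Hecke algebras.

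We have not proved the converse of Theorem \ref{rigid} in full. For the groups excluded in Corollary \ref{iff}, there remain finitely many conformal pairs outside \eqref{list}, such as $SL_8$ with $\wedge^3V\oplus V$ and the spin groups with spinor matter. Theorem \ref{criterion} does not depend on the list, so what is missing for them is a suitable direction $\xi$ and operators satisfying its condition (c).

We also do not determine the full automorphism group in the conformal case. It would be interesting to know whether $\gamma$ and $\sigma$, or suitable roots of them, generate a subgroup of finite index, and whether $\sigma$ permutes the canonical basis of \cite{CW23}. Finally, in cases (I) and (II) the centralizer of $Z^\vee$ should describe the strongly coupled matter of the dual theory. For $SL_3$ with six flavors, the prediction of \cite{AS} is that it has an $E_6$ symmetry.

\end{document}
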